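\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Jh}{\widehat{J}}
\newcommand{\Wh}{\widehat{W}}
\newcommand{\Ho}{H^{\mathrm{out}}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Desingularizing minimal surfaces without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

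\begin{abstract}
We prove that in any closed Riemannian $3$-manifold a closed immersed minimal surface which has no Jacobi fields, and whose self-intersections are transverse double curves, is a limit of closed embedded minimal surfaces. No symmetry is assumed. When there are Jacobi fields and all are integrable, we desingularize surfaces selected by extremizing an explicit functional of the intersection angle. We give two applications. For a generic metric, every connected union of two or more closed embedded minimal surfaces, with triple points allowed and with arbitrary multiplicities, is a varifold limit of connected embedded minimal surfaces. The round $3$-sphere contains a sequence of embedded minimal surfaces whose normalized area measures converge to the normalized volume measure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The general framework}
Closed minimal surfaces in a $3$-manifold often intersect, and in positive Ricci curvature they always do \cite{Fr}. Their union is a stationary varifold, and a basic question is whether it is a limit of smooth embedded minimal surfaces. Lawson's surfaces $\xi_{g,1}$ \cite{La} show that two orthogonal great spheres in $\Sph^3$ form such a limit. Near the circle of intersection they resemble a small singly periodic Scherk surface, or Scherk tower.

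Traizet \cite{Tr} and Kapouleas \cite{K1} turned this picture into a gluing construction, for vertical planes and for coaxial catenoids and planes respectively. In $\Sph^3$, symmetric collections of Clifford tori were desingularized by Choe and Soret \cite{CS} by solving Plateau problems, and by Kapouleas and Wiygul \cite{KW} by gluing; see also \cite{Ket} for min-max constructions. These works use a symmetry group which leaves only boundedly many handles in a fundamental domain. Without one, each handle can move by itself, and the linearized operator has an unbounded number of small eigenvalues.

Kapouleas announced a desingularization theorem without symmetry in \cite[Theorem F]{K2} and outlined a proof in \cite{K3}. The last section of \cite{KW} draws consequences from it. As far as we know the full proof has not appeared. The announced theorem makes three assumptions on the given transversely intersecting surface: it has no Jacobi fields, the pieces into which the intersection curves cut it have no Dirichlet Jacobi fields, and there are no triple points. The first assumption always fails in the round sphere unless symmetries are imposed. Removing the third is described in \cite[Section 1]{K3} as requiring new model surfaces which desingularize three planes.

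In this article we prove a general desingularization theorem, by a different method, and go beyond each of these assumptions. The Main Theorem \ref{main} shows first that \emph{every closed immersed minimal surface $W$ with only transverse double curves and no Jacobi fields is a limit of embedded minimal surfaces}. Nothing is assumed about the pieces, or about orientability. The numbers $n_i$ of periods along the double circles $\Gamma_i$ can be prescribed, provided that they are large and have bounded ratios. (The announced theorem does not restrict the ratios, and it allows boundary.) The theorem also covers surfaces whose Jacobi fields are integrable. Desingularization lowers the area, to leading order, by
\begin{equation}\label{energy}
\Ec_n(W)=\sum_i\frac1{2\pi n_i}\Big(\int_{\Gamma_i}\sqrt{c(\theta)}\Big)^2,
\qquad
c(\theta)=-4\Big(\cos^2\tfrac\theta2\,\log\cos\tfrac\theta2+\sin^2\tfrac\theta2\,\log\sin\tfrac\theta2\Big),
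\end{equation}
where $\theta\in(0,\pi)$ is the angle between the sheets. We obtain embedded minimal surfaces whenever this functional has its maximum, or its minimum, in the interior of the family to which $W$ belongs.

Because it needs no symmetry, the theorem can be applied to its own output. In this way we treat triple points without new models, and higher multiplicities as well. Theorem \ref{generic} states that \emph{for a generic metric, if $T_1,\dots,T_k$, $k\ge2$, are distinct connected closed embedded minimal surfaces with connected union, then $m_1T_1+\dots+m_kT_k$ is a limit of connected embedded minimal surfaces for all positive integers $m_j$}. The closest earlier results for generic metrics are the doublings of index one surfaces by Chu and Stern \cite{ChS}, which are also found by extremizing an interaction energy, and the scarring along stable surfaces proved by Song and Zhou \cite{SZ}.

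Finally we return to Clifford tori. Marques, Neves, and Song \cite{MNS} proved that minimal hypersurfaces equidistribute on average for generic metrics, and asked when the individual hypersurfaces can do so. In Theorem \ref{equi} we desingularize many Clifford tori in a position maximizing \eqref{energy}, and obtain \emph{embedded minimal surfaces which individually equidistribute in the round $\Sph^3$}.

\subsection*{Outline of the approach}
Let $\e$ be the scale of the handles. We first construct initial surfaces which are minimal to every order in $\e$, modulo a space of fixed finite dimension. Any bound for the inverse of the linearized operator by a power of $1/\e$ is then sufficient. This strategy is familiar from other concentration problems, for example \cite{MMP}. We prove the bound by blowing up at all scales, in the spirit of \cite{AL,Si}. Two facts control the small eigenvalues. One is a Liouville theorem on the whole tower, with no periodicity assumed. It combines the subdivision into hemispheres of Montiel and Ros \cite{MR} with Floquet theory as in \cite{KP}. The other is a conserved flux, which prevents the handles from sliding relative to one another. The finitely many remaining parameters are fixed by extremizing area, a variational reduction as in \cite{AB}.

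\subsection*{Organization of the presentation}
Section \ref{Stow} concerns the towers, and Section \ref{Sconf} the surfaces to be desingularized. The initial surfaces are built in Section \ref{Sinit} and the linear estimate is proved in Section \ref{Slin}. Section \ref{Smain} contains the main theorem, and Section \ref{Sfur} the two applications.

\subsection*{Notation and conventions}
Throughout, $(M,g)$ is a smooth closed Riemannian $3$-manifold and $|\Sigma|$ is the area of a surface $\Sigma$. Given a local unit normal $\nu$ we set $A=-\nabla\nu$, $H=\operatorname{tr}A$, and
\[
\Lc=\Delta+|A|^2+\operatorname{Ric}(\nu,\nu).
\]
Quantities which are odd in $\nu$ are sections of the normal bundle, so surfaces may be one-sided. Under a variation with velocity $V$ the area changes at the rate $-\int H\ip V\nu$, and $H$ at the rate $\Lc\ip V\nu+\ip V{\nabla H}$. We write $O(\e^\infty)$ for a quantity which, together with each of its derivatives in all variables and parameters, is $O(\e^N)$ for every $N$.

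\section{The Scherk towers}\label{Stow}

For $\alpha\in(0,\pi/2)$ the Scherk tower $S=S_\alpha\subset\R^3$ is the embedded minimal surface
\begin{equation}\label{scherk}
\cos^2\!\alpha\,\cosh\frac{x}{\cos\alpha}-\sin^2\!\alpha\,\cosh\frac{y}{\sin\alpha}=\cos z .
\end{equation}
We use the following classical facts; see \cite[Section 2]{K1}. The tower is invariant under the reflections in the coordinate planes and under the translation $\mathsf T$ by $2\pi e_3$. Outside a vertical cylinder it consists of four \emph{wings}, which are exponentially decaying graphs over the half-planes
\[
|y|\cos\alpha-|x|\sin\alpha=b,\qquad b=\sin2\alpha\,\log\cot\alpha .
\]
The Gauss map takes $S/\mathsf T$ conformally and bijectively onto $\Sph^2$ with four points of the equator removed. It takes each \emph{half-period} $S\cap\{j\pi<z<(j+1)\pi\}$ onto an open hemisphere.

Let $\rho$ be the horizontal coordinate along the wings. For $1\le j\le4$ let $\chi_j$ be a cutoff function of $\rho$, supported on the $j$th wing and equal to $1$ for large $\rho$. A function on $S/\mathsf T$ is \emph{rapidly decaying} if it and all its derivatives are $O(\rho^{-N})$ for every $N$. Translations give the Jacobi fields $\ip e\nu$, $e\in\R^3$, of which $\Jh=\ip{e_3}\nu$ is rapidly decaying. Dilation gives the Jacobi field $D=\ip q\nu$, where $q$ is the position vector. We have
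\begin{equation}\label{odd}
D\circ\mathsf T=D+2\pi\Jh,\qquad \int_{S/\mathsf T}\nu\otimes A=0 .
\end{equation}
The second identity holds because the integral is a $3$-tensor on $\R^3$ invariant under the symmetry $q\mapsto-q$.

\begin{lemma}\label{deficit}
The part of $S/\mathsf T$ in $\{x^2+y^2\le R^2\}$ has area $2\pi(4R-c(2\alpha))+O(1/R)$.
\end{lemma}

\begin{proof}
The field $(x,y,0)$ has divergence $1+\Jh^2$ along $S$. The divergence theorem gives the formula with $\tilde c(\alpha)=\frac1{2\pi}\int_{S/\mathsf T}\Jh^2$ in place of $c(2\alpha)$. Now vary $\alpha$. Up to exponentially small errors, each of the four boundary curves is a vertical circle of length $2\pi$ over a point $\sqrt{R^2-b^2}\,e+b\,e^\perp$, where $e$ is the direction of the wing and $e^\perp=de/d\alpha$. Its velocity has conormal component $-b+O(1/R)$. Hence $\tilde c'=4b=\frac{d}{d\alpha}c(2\alpha)$. Finally, projecting to the $xy$-plane and using \eqref{scherk},
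\[
\tilde c(\alpha)=\frac1\pi\iint_{\R^2}\frac{\big(1-(\cos^2\!\alpha\cosh\xi-\sin^2\!\alpha\cosh\eta)^2\big)_+^{1/2}}{\cosh\xi+\cosh\eta}\,d\xi\,d\eta .
\]
By dominated convergence this tends to $0$ as $\alpha\to0$, as does $c(2\alpha)$.
\end{proof}

\begin{lemma}\label{inner}
Let $E$ be rapidly decaying on $S/\mathsf T$, with $\int E\Jh=0$. There are constants $\sigma_j,\sigma_j'$ and a rapidly decaying $U_0$ such that $U=\sum\chi_j(\sigma_j\rho+\sigma_j')+U_0$ solves $\Lc U=E$. If $\alpha$ and $E$ depend smoothly on parameters, then $\sigma_j,\sigma_j',U_0$ can be chosen to do so.
\end{lemma}

\begin{proof}
Green's formula gives $\int\ip e\nu\Lc(\chi_j\rho)=2\pi\ip e{\nu_j}$, where $\nu_j$ is the limit of $\nu$ on the $j$th wing. The $\nu_j$ span the horizontal plane, so we can choose the $\sigma_j$ to make $E'=E-\sum\sigma_j\Lc(\chi_j\rho)$ orthogonal to every $\ip e\nu$. The Gauss map turns $\Lc U'=E'$ into $(\Delta_{\Sph^2}+2)U'=\nu_*(E'dA)$, which is therefore solvable. The solution is bounded, because the Green's function has a logarithmic singularity, $E'$ decays rapidly, and $\rho$ is comparable to minus the logarithm of the distance to the puncture. On each wing the flat Laplacian of $U'$ is then rapidly decaying, and Fourier series in $z$ show that $U'$ is a constant plus a rapidly decaying function.

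We have thus found a right inverse of $(U,\mu)\mapsto\Lc U+\mu\Jh$, $\mu\in\R$. If the towers are identified by maps preserving $(\rho,z)$ on the wings, the operators for nearby $\alpha$ differ by operators with small exponentially decaying coefficients. A Neumann series gives smooth dependence locally, and a partition of unity in the parameters gives it globally.
\end{proof}

\begin{lemma}\label{positive}
Let $v$ be a complex Jacobi field on $S$ which is bounded and has finite Dirichlet integral on a half-period $\Omega$. Then $\int_\Omega(|\nabla v|^2-|A|^2|v|^2)\ge0$, with equality only if $v=\ip e\nu$ for some $e\in\mathbb C^3$.
\end{lemma}

\begin{proof}
On the hemisphere $v$ is an $H^1$ solution of $\Delta v+2v=0$, and the integral becomes $\int(|\nabla v|^2-2|v|^2)$. In spherical coordinates the $k$th Fourier mode of $v$ is
\[
c_k\,(|k|+\cos\vartheta)\tan^{|k|}(\vartheta/2)\,e^{ik\varphi},
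\]
and it contributes $2\pi|k|(k^2-1)|c_k|^2$. The modes with $|k|\le1$ are the linear functions. In the case of equality, unique continuation extends $v=\ip e\nu$ from $\Omega$ to $S$.
\end{proof}

For a Jacobi field $v$ of polynomial growth on $S$ we define the \emph{flux}
\[
\omega(v)=\int_{S\cap\{z=h\}}\big(\Jh\,\partial_\eta v-v\,\partial_\eta\Jh\,\big),
\]
where $\eta$ is the upward conormal. By Green's formula it is independent of $h$.

\begin{prop}\label{liouville}
\begin{enumerate}[(i)]
\item $\omega(\ip e\nu)=0$ for all $e$, and $\omega(D)<0$.
\item Let $v$ be a Jacobi field on $S$ with $|v-s(z)\Jh|\le C(1+|q|)^{1/2}$ for some Lipschitz function $s$. Then $v=\ip e\nu+\lambda D$ for some $e\in\R^3$ and $\lambda\in\R$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Averaging over $h\in[0,2\pi]$ expresses $\omega(\ip e\nu)$ through contractions of the integral in \eqref{odd}, so it vanishes. Since $\Jh=0$ on $\{z=0\}$, integration by parts and \eqref{odd} give
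\[
\int_{0<z<2\pi}\big(|\nabla D|^2-|A|^2D^2\big)=2\pi\int_{z=0}D\,\partial_\eta\Jh=-2\pi\,\omega(D).
\]
The left side is positive by \ref{positive}, because $D$ is not periodic.

(ii) For $\xi\notin2\pi\Z$ let $\Lc_\xi:H^2\to L^2$ be $\Lc$ acting on functions with $u\circ\mathsf T=e^{i\xi}u$, the norms being taken over one period. On such functions the flat Laplacian of a wing has a spectral gap at $0$. So $\Lc_\xi$ is Fredholm and self-adjoint, and any $u$ in its kernel decays exponentially. Then the integral of $|\nabla u|^2-|A|^2|u|^2$ over a period vanishes. By \ref{positive} $u$ is periodic, so $u=0$. Hence $\Lc_\xi$ is invertible. After conjugation by $e^{i\xi z/2\pi}$ its inverse is smooth in $\xi$, and locally in $\xi$ this remains true on spaces with a small exponential weight in $\rho$.

Take $f\in C_c^\infty(S)$ and a smooth function $\mu$ on $\R/2\pi\Z$ vanishing near $0$. The function
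\[
u=\int_0^{2\pi}\mu(\xi)\,\Lc_\xi^{-1}\Big(\sum_je^{-ij\xi}f\circ\mathsf T^j\Big)d\xi
\]
decays exponentially in $\rho$, and faster than any power of $|z|$ by integration by parts in $\xi$. The same holds for its derivatives, so $\int v\Lc u=0$. This says that the Fourier transform of the sequence $j\mapsto\int v\,(f\circ\mathsf T^j)$ is supported at $0$. The sequence is therefore a polynomial in $j$, of degree at most one by the growth of $v$. Thus $v\circ\mathsf T-v$ is periodic.

A periodic Jacobi field which is $O(\rho^{1/2})$ has removable singularities on $\Sph^2$, so it is a translation field. Hence $v\circ\mathsf T^j=v+j\ip{e'}\nu$ for some $e'$. On $\{z=0\}$, where $\Jh=0$, the growth assumption forces $\ip{e'}\nu=0$, and so $e'=2\pi\lambda e_3$. Now $v-\lambda D$ is periodic and $O(\rho^{1/2})$, so it is a translation field.
\end{proof}

\section{The initial configurations}\label{Sconf}

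\subsection*{Configurations and families}

\begin{definition}\label{config}
A \emph{configuration} is a minimal immersion into $M$ of a closed, possibly disconnected, surface $W$, such that no point has more than two preimages, the two sheets are transverse at each double point, and the set $\Gamma$ of double points is nonempty. Then $\Gamma$ is a disjoint union of circles $\Gamma_1,\dots,\Gamma_I$. We write $\Wh$ for the compact surface with boundary obtained by cutting $W$ along the preimage of $\Gamma$.

The sheets divide a normal plane of $\Gamma_i$ into two pairs of opposite quadrants. We call $\Gamma_i$ \emph{twisted} if these pairs are exchanged on going once around it. A vector $n\in(0,\infty)^I$ is \emph{admissible} if $n_i\in\frac12+\Z$ for twisted $\Gamma_i$, and $n_i\in\Z$ otherwise.
\end{definition}

\begin{definition}\label{family}
A \emph{nondegenerate family} is a smooth family of configurations $W_p$, parametrized by a compact connected manifold $\Pc$, possibly with boundary, such that the normal velocity defines an isomorphism from $T_p\Pc$ onto the space $K=K_p$ of Jacobi fields of $W_p$ for every $p$. The circles $\Gamma_i$ are assumed to be labelled and oriented continuously in $p$.
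\end{definition}

A configuration without Jacobi fields is a nondegenerate family with $\Pc$ a point. We fix a nondegenerate family and usually suppress $p$. The area $|W|$ does not depend on $p$. We also use a parameter $a$ in a compact box in $(0,\infty)^I$. All choices below are smooth in $(p,a)$, and all estimates are uniform in $(p,a)$.

\subsection*{Coordinates}
Parametrize $\Gamma_i$ by $t\in\R/2\pi a_i\Z$ so that, with $\ell=|\partial_t|$,
\begin{equation}\label{spacing}
c(\theta)\,\ell^2=\gamma_i\ \text{ is constant on }\Gamma_i.
\qquad\text{Then}\qquad\sum_i\int_{\Gamma_i}c(\theta)\ell^2\,dt=\Ec_a(W).
\end{equation}
Extend $t$ by nearest point projection, and let $x=(x_1,x_2)$ be the signed distances to the two sheets. Then $(x,t)$ are coordinates on a \emph{tube} $\{|x|<4r_0\}$, except that $x$ changes by a signed permutation on going around $\Gamma_i$. Let $d$ be the distance to $\Gamma$. Fix a smooth function $\zeta$ equal to $1$ on $(-\infty,r_0/2]$ and to $0$ on $[r_0,\infty)$.

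Choose a line bundle along $W$, transverse to $W$, which in the tubes is spanned by $\partial_2$ on $\{x_2=0\}$ and by $\partial_1$ on $\{x_1=0\}$. We identify its sections with their normal components. We form their graphs with a tubular neighborhood map which in the tubes is addition in coordinates. Every smooth normal section of $W$ equals $\ip V\nu$ for a smooth vector field $V$ on $M$, because each of $\partial_1,\partial_2$ is transverse to one sheet and tangent to the other.

Fix a smooth function $\chi_0\ge0$ on $W$ which vanishes in the tubes but does not vanish identically on any component. By unique continuation the form $\int\chi_0kk'$ is positive definite on $K$.

\subsection*{Towers for a given inner product}
Let $G$ be an inner product on $\R^3=\{(X_1,X_2,z)\}$, and let $2\alpha$ be the $G$-angle of the wedge $\{X_1,X_2>0\}$. There is a linear similarity from Euclidean space to $(\R^3,G)$ which fixes $e_3$ and takes $\{|y|\cos\alpha<|x|\sin\alpha\}$ onto $\{X_1X_2>0\}$. The image $S_G$ of $S_\alpha$ depends only on $G$, and smoothly. The results of Section \ref{Stow} transfer to it, with lengths multiplied by $|e_3|_G$. If $P$ is a signed permutation of $(X_1,X_2)$, then \eqref{scherk} shows that
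\begin{equation}\label{mono}
S_{P_*G}=PS_G\ \text{ if $P$ preserves the sign of $X_1X_2$,}\qquad S_{P_*G}=PS_G+\pi e_3\ \text{ otherwise.}
\end{equation}
The $j$th wing of $S_G$ has direction $\mathbf e_j\in\{\pm\partial_1,\pm\partial_2\}$. We take $\rho$ to be the coordinate in this direction and write $\mathbf e_j'$ for the other coordinate vector. On $S_G/\mathsf T$ we then have
\[
X=\sum_j\chi_j\,(\rho\,\mathbf e_j+b_j\mathbf e_j')+X^0,
\]
with constants $b_j$ and with $X^0$ rapidly decaying. We extend $\rho$ to a smooth positive function on $S_G/\mathsf T$.

\section{The initial surfaces}\label{Sinit}

\subsection*{Definition and basic properties}
An initial surface depends on a scale $\e>0$, on phases $\tau_i\in\R/2\pi\Z$, and on \emph{data} $\dd=(\Psi,u,w)$. Here $\Psi$ is a diffeomorphism of $M$ near the identity, $u$ is a section over $\Wh$ which is smooth up to the boundary, and $w(t,X,z)\in\R^3$ is smooth, $2\pi$-periodic in $z$, and rapidly decaying in $X$. On going around $\Gamma_i$ the field $w$ transforms according to \eqref{mono}. We assume that $w$ and $u|_{\partial\Wh}$ are small. We always work in the metric $\Psi^*g$, so that the corresponding surface in $(M,g)$ is the image under $\Psi$.

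Let $G(t)$ be $\Psi^*g$ at the point $t\in\Gamma$, and put $S_t=S_{G(t)}/\mathsf T$. Let $\beta$ be the section over $\Wh$ which equals $\zeta(r)b_j(t)\mathbf e_j'$ at $(r\mathbf e_j,t)$ and vanishes outside the tubes. Write $(\beta+u)_j(t,r)$ for the value of $\beta+u$ at that point.

\begin{definition}\label{surface}
Away from $\Gamma$ the surface $\Sigma=\Sigma(\e,\tau,\dd)$ is the graph of $\e(\beta+u)$ over $\Wh$. Near $\Gamma_i$ it is the image of the set of $(t,q)$ with $q\in S_t$, $z(q)=t/\e+\tau_i \bmod 2\pi$, and $\e\rho\le2r_0$, under the map
\[
\Phi(t,q)=\Big(\sum_j\chi_j\big[\e\rho\,\mathbf e_j+\e(\beta+u)_j(t,\e\rho)\big],\ t\Big)+\e\,\zeta(\e\rho)\big((X^0,0)+w(t,q)\big).
\]
\end{definition}

The two descriptions agree for $\e\rho\ge r_0$. By \eqref{mono} the surface closes up when $n=a/\e$ is admissible. Local quantities are defined for all $(\e,a)$. Since every $a$ is a limit of points $\e n$ with $n$ admissible and $\e\to0$, identities for Taylor coefficients at $\e=0$ may be proved using closed surfaces. A change of the origin of $t$ only shifts $\tau$, so the pairs $(p,\tau)$ form a torus bundle over $\Pc$. We measure derivatives in $(p,\tau)$ using finitely many local choices of origin.

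\begin{lemma}\label{twoscale}
Let $\Ho(\e,\dd)$ be the mean curvature of the graph of $\e(\beta+u)$ over $\Wh$. Near $\Gamma$ the mean curvature of $\Sigma$ is
\[
H=\sum_j\chi_j\Ho_j(t,\e\rho)+\e^{-1}E(t,q),
\]
where $E=E(\e,\dd)$ is a rapidly decaying function on $\bigcup_tS_t$, independent of $\tau$. Both $\Ho$ and $E$ are smooth up to $\e=0$, jointly with any finite set of parameters on which $\dd$ depends smoothly. For $E$ this holds in every seminorm of rapid decay. If $w=0$ and $u|_{\partial\Wh}=0$, then $E(0,\dd)=0$.
\end{lemma}

\begin{proof}
Identify the $S_t$, locally in $t$ and the parameters, by maps preserving $(\rho,z)$ on the wings. Treat $r=\e\rho$ as an independent variable, in the region where $r$ is small or $\rho$ is large. For small $\e$ only this region is used. Let $\Ac$ be the class of smooth functions of $(\e,t,r,q)$ and the parameters which on each wing differ from a function independent of $q$ by a rapidly decaying function. This class is closed under composition with smooth maps.

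On the set $z(q)=t/\e+\tau_i$ the point $q$ is a local coordinate. Differentiation along a vector field $V$ in $q$, with constant coefficients on the wings, acts as
\[
V+\e\Big(\frac{Vz}{1-\e\,\partial_tz}\,\partial_t+(V\rho)\,\partial_r\Big).
\]
It follows that $\Phi$, $\e^{-1}\partial\Phi$, and $\e^{-1}\partial^2\Phi$ are represented by elements of $\Ac$, and $\e^{-1}\partial\Phi$ is uniformly injective in our region. As $\e H$ is a smooth function of these and of $\e$, it is represented by an element of $\Ac$. Its limit on a wing is found by omitting the rapidly decaying terms, so it is $\e\Ho_j$. The difference $\e H-\e\sum\chi_j\Ho_j$ is rapidly decaying and vanishes for $r\ge r_0$. Substituting $r=\e\rho$ preserves rapid decay and smoothness in $\e$, and gives $E$. In the last assertion $E(0,\dd)$ is the mean curvature of $S_t$ for $G(t)$.
\end{proof}

We call a family of data $\dd_\e$, smooth in $\e\ge0$, \emph{centered} if $\Psi_0$ preserves $W$, $u_0|_{\partial\Wh}=0$, and $w_0=0$. For such a family, $\Sigma$ dilated by $1/\e$ at a point of $\Gamma$ is close on compact sets to a tower. Outside $\{d\le R\e\}$, for large $R$, it is a graph over $W$ of height $O(\e)$ and small slope. So for small $\e$ it is embedded, it has bounded geometry at scale $\e$, and its normal injectivity radius is at least $\e/C$. Each period of a tower has Euler characteristic $-2$, so $\Sigma$ has Euler characteristic $\chi(W)-2\sum n_i$.

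Let $-\e J_i$ be the normal velocity of $\Sigma$ when $\tau_i$ varies, and put $J=\sum J_i$. Then $J_i$ is supported in the tube of $\Gamma_i$. It is rapidly decaying, as one sees by holding $(t,\rho)$ fixed on the wings. Put $\varpi=(1+d/\e)^{-1}$, and use hats for quantities on the towers $S_t$ belonging to $\Psi_0$. The representation in $\Ac$ shows that in the tubes, for every $N$,
\begin{equation}\label{geom}
\nu=\widehat\nu+O(\e+d),\qquad A=\e^{-1}\widehat A+O(1),\qquad |J-\Jh|+|\e\nabla J-\widehat\nabla\Jh|=O(\e\varpi^N),
\end{equation}
and that the induced metric is that of $S_t$ multiplied by $\e^2$, up to a relative error $O(\e+d)$. One period occupies a $t$-interval of length $2\pi\e$. Hence for rapidly decaying $f(t,q)$
\begin{equation}\label{integ}
\int_\Sigma f=\frac\e{2\pi}\int_\Gamma\Big(\int_{S_t}f\Big)dt+O(\e^2).
\end{equation}

\subsection*{Area and balancing}

\begin{lemma}\label{balance}
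Let $\dd_\e$ be centered, and compute $\theta$ and $\ell$ in the metric $\Psi_0^*g$. Then
\begin{enumerate}[(i)]
\item $|\Sigma|=|W|-\e\int_\Gamma c(\theta)\ell^2dt+o(\e)$, uniformly in $\tau$;
\item $E(\e,\dd_\e)=\e E_1+O(\e^2)$, where $\int_{S_t}E_1\Jh=-2\pi\,\partial_t\big(c(\theta)\ell^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the metric $\Psi_\e^*g$ the surface $W$ has mean curvature $O(\e)$ and area $|W|+O(\e^2)$. Fix a large $R$. Within distance $R\e$ of $\Gamma$, Lemma \ref{deficit} shows that the area of $\Sigma$ minus that of $W$ is $\e^2(-2\pi c\,\ell^2+O(1/R)+o(1))$ per period. The rest of $\Sigma$ is a normal graph of height $O(\e)$ and slope $O(\e+\varpi^N)$. Its domain differs from the rest of $W$ by strips of width $O(\e/R)+o(\e)$. So these remaining parts differ in area by $O(\e/R)+o(\e)$. Let $\e\to0$ and then $R\to\infty$.

(ii) Let $V$ be a vector field tangent to $W$ and equal to $\varphi(t)\partial_t$ near $\Gamma$, with flow $\Theta^\lambda$. The data $(\Psi_\e\circ\Theta^\lambda,u_\e,w_\e)$ are centered for each small $\lambda$. As $\lambda$ varies, the corresponding surfaces in $(M,g)$ move with a velocity whose pullback is $V+O(\e)$. Its normal component is $\varphi\Jh+O(\e)$, since $V$ is tangent to $W$. Also $H=E_1+O(\e)$. By \eqref{integ},
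\[
\frac d{d\lambda}|\Sigma|=-\frac\e{2\pi}\int_\Gamma\varphi\Big(\int_{S_t}E_1\Jh\Big)dt+O(\e^2).
\]
Integrate in $\lambda$, compare the coefficients of $\e$ with (i), and differentiate at $\lambda=0$. Pulling back by $\Theta^\lambda$ changes $c\,\ell^2$ at the rate
\begin{equation}\label{rate}
\varphi\,\partial_t(c\,\ell^2)+2\varphi'c\,\ell^2,
\end{equation}
whose integral is $-\int\varphi\,\partial_t(c\,\ell^2)\,dt$. As $\varphi$ is arbitrary, (ii) follows.
\end{proof}

\subsection*{Correction to all orders}

\begin{prop}\label{formal}
There are a centered family $\dd_\e$ with $\Psi_0=\mathrm{id}$, and a smooth family $k_\e\in K$ with $k_0=0$, such that $E=O(\e^\infty)$ and $\Ho=\chi_0k_\e+O(\e^\infty)$.
\end{prop}

\begin{proof}
Suppose that for some $m\ge1$ we have such families with
\begin{equation}\label{ind}
E=\e^mE_m+O(\e^{m+1}),\qquad \Ho=\chi_0k_\e+O(\e^m).
\end{equation}
For $m=1$ we take $\dd=(\mathrm{id},0,0)$ and $k=0$. We pass to $m+1$ in three steps.

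\emph{Step 1: sliding the handles.} We arrange that $P(t)=\int_{S_t}E_m\Jh$ vanishes. For $m=1$ it does, by \ref{balance}(ii) and \eqref{spacing}. Let $m\ge2$. In the tubes $H=\e^{m-1}E_m+O(\e^m)$, so
\[
\partial_{\tau_i}|\Sigma|=\e\int_\Sigma HJ_i=\frac{\e^{m+1}}{2\pi}\int_{\Gamma_i}P\,dt+O(\e^{m+2}).
\]
The area is periodic in $\tau_i$, so $\int_{\Gamma_i}P\,dt=0$. We can therefore solve $4\pi\gamma_i\varphi''=P$ on each $\Gamma_i$. Let $\Theta^\lambda$ be the flow associated with $\varphi$ in the proof of \ref{balance}. For the data $(\Psi_\e\circ\Theta^\lambda,u_\e,w_\e)$ both $E$ and $\Ho$ vanish at $\e=0$ for all $\lambda$. So $E=\e\widetilde E(\e,\lambda)$ and $\Ho=\e\widetilde H(\e,\lambda)$ with $\widetilde E$ and $\widetilde H$ smooth. Since $\widetilde E(0,0)=0$, \ref{balance}(ii) and \eqref{rate} give
\[
\int_{S_t}\partial_\lambda\widetilde E(0,0)\,\Jh=-4\pi\gamma_i\varphi''=-P .
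\]
Taking $\lambda=\e^{m-1}$ preserves \eqref{ind} and makes the new $P$ zero.

\emph{Step 2: correcting the towers.} By \ref{inner} we can solve $\Lc U=-E_m$ on $S_t$, smoothly in $t$. Since $\ip{\mathbf e_j'}{\widehat\nu}$ tends exponentially to a nonzero constant on the $j$th wing, we can write
\[
U=\Big\langle\sum_j\chi_j(\sigma_j\rho+\sigma_j')\,\mathbf e_j'+w',\ \widehat\nu\Big\rangle
\]
with $w'$ rapidly decaying. Extend $w'$ off $S_t$. Add $\e^mw'$ to $w$, and add $\zeta(r)(\e^{m-1}\sigma_jr+\e^m\sigma_j')\mathbf e_j'$ to $u_j(t,r)$. The family stays centered, and $\Ho$ changes by $O(\e^m)$. Over a compact subset of $S_t$ the surface dilated by $1/\e$ moves normally by $\e^mU+O(\e^{m+1})$, so $\e H$ changes by $\e^m\Lc U+O(\e^{m+1})$. Thus the Taylor coefficients of $E$ now vanish through order $m$, and $E=O(\e^{m+1})$ by \ref{twoscale}.

\emph{Step 3: correcting the sheets.} Write $\Ho=\chi_0k_\e+\e^mh+O(\e^{m+1})$, with $h$ smooth on $\Wh$. Choose $k'\in K$ so that $\chi_0k'-h$ is orthogonal to $K$, and solve $\Lc f=\chi_0k'-h$ on the closed surface $W$. The right side is bounded, so $f$ is $C^1$ on $W$. It is smooth up to the boundary on $\Wh$: differentiate the equation along the cut, and recover the normal derivatives from the equation. Hence $f=\ip V\nu+u'$, where $V$ is a smooth vector field on $M$, and $u'$ is smooth on $\Wh$ and vanishes on $\partial\Wh$ with its gradient.

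Compose $\Psi_\e$ with the time $\e^m$ flow of $V$, add $\e^{m-1}u'$ to $u$, and add $\e^mk'$ to $k_\e$. Then $\Ho$ changes by $\e^m\Lc f+O(\e^{m+1})$, as required. The change of $\Psi$ changes $E$ by $O(\e^{m+1})$, because $E$ vanishes at $\e=0$ for every $\Psi$. So does the change of $u$, because $\e^{m-1}u'(t,\e\rho)=O(\e^{m+1})$ on compact subsets of $S_t$. This gives \eqref{ind} for $m+1$.

The changes at stage $m$ are $O(\e^{m-1})$, so each Taylor coefficient of the data is changed only finitely often. Each correction solves linear equations, so it can be chosen smoothly in $(p,a)$ by a partition of unity. Writing $\Psi_\e$ as the pointwise exponential of a vector field and applying Borel's lemma completes the proof.
\end{proof}

From now on $\Sigma$ is defined by these data. We transplant sections supported outside the tubes from $W$ to $\Sigma$ by the graph map. Then
\begin{equation}\label{small}
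H=\chi_0k_\e+O(\e^\infty),\qquad \Lc J_i=O(\e^\infty),
\end{equation}
where the second identity follows by differentiating the first in $\tau_i$.

\section{The linearized equation}\label{Slin}

Let $\Kc$ be the span of $\chi_0K$ and $J_1,\dots,J_I$. Its dimension is independent of $\e$. In this section $\|\cdot\|$ is the supremum norm on $\Sigma$, and orthogonality refers to $L^2(\Sigma)$.

\begin{prop}\label{linear}
For all small $\e$, if $\Lc v=f+\kappa$ on $\Sigma$ with $v\perp\Kc$ and $\kappa\in\Kc$, then $\|v\|+\|\kappa\|\le\e^{-3}\|f\|$.
\end{prop}

\subsection*{Fluxes and test sections}
For a section $v$ and almost every $t_0\in\Gamma$ put
\[
F_v(t_0)=\int_{\Sigma\cap\{t=t_0\}}\big(J\,\partial_\eta v-v\,\partial_\eta J\big),
\]
where $\eta$ is the conormal in the direction of increasing $t$. By Green's formula
\begin{equation}\label{green}
F_v(t_2)-F_v(t_1)=\int_{\{t_1<t<t_2\}}(J\Lc v-v\Lc J).
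\end{equation}
A \emph{cell} is the part of $\Sigma$ in a tube lying over a $t$-interval of length $2\pi\e$.

\begin{lemma}\label{test}
Let $\e\le r\le1$, let $Z$ be a vector field with $|\nabla^lZ|\le Cr^{-l}$ for $l\le2$, and put $\psi=\ip Z\nu$. Then
\begin{enumerate}[(i)]
\item $\Lc\psi=-2\ip A{\nabla Z}+O(r^{-2})$;
\item $F_\psi=O(\e/r)$;
\item for each cell $\Pi$, bounded constant vector $e$, and $h$ with $\e\le h\le\min(r,r_0)$,
\[
\int_{\Pi\cap\{d\le h\}}\ip e\nu\ip A{\nabla Z}=O\Big(\frac\e r\Big(h+\frac\e h\Big)\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) expand $\Delta\ip Z\nu$. By the Codazzi equation $\Delta\nu+|A|^2\nu$ equals $-\nabla H$ plus a bounded curvature term, and $H$ and $\nabla H$ are bounded by \eqref{small}.

For (ii), the average of $F_\psi$ over the interval of a cell $\Pi$ is $(2\pi\e)^{-1}\int_\Pi\ip{J\nabla\psi-\psi\nabla J}{\nabla t}$. By \eqref{geom} this differs by $O(\e/r)$ from the flux of a translation field on a tower, which is zero by \ref{liouville}(i). By \eqref{green} and (i), the oscillation of $F_\psi$ on the interval is $O(\e/r)$.

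For (iii) use \eqref{geom}. The bounded part of $A$ contributes $O(\e h/r)$. In the term with $\widehat A$, freeze $\nabla Z$ at a point of $\Gamma$ and integrate over the whole of $S_t$. This makes an error $O(\e^2/rh)$, and the resulting integral vanishes by \eqref{odd}.
\end{proof}

\subsection*{A decomposition}
Fix a nonnegative compactly supported smooth function $\phi(|X|,z)$ which is positive on a large ball. Given $v$ and $t_0\in\Gamma$, let $Y(t_0)\in\operatorname{span}\{\partial_1,\partial_2\}$ and $s(t_0)\in\R$ minimize
\[
\int_\Sigma\phi\big(|x|/\e,(t-t_0)/\e\big)\,\big|v-\ip Y\nu-sJ\big|^2 .
\]
The three translation fields are linearly independent on every open subset of a tower. So after dilation by $1/\e$ this least squares problem is uniformly nondegenerate, and $(Y,s)$ is linear in $v$ and smooth in $t_0$. We extend $Y$, and likewise any constant vector, to the vector field $\zeta(|x|)Y(t)$. Define $v^\flat$ and a seminorm by
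\begin{equation}\label{decomp}
v=\ip Y\nu+s(t)J+v^\flat,\qquad
[v]=\|Y\|_{C^{1/2}(\Gamma)}+\e^{1/2}\sup|s'|+\sup\frac{|v^\flat|}{(\e+d)^{1/2}} .
\end{equation}
The oscillation of $s$ on $\Gamma_i$ is at most $C\e^{-1/2}[v]$, and both $\int J_i^2$ and $\int|J_i|$ are comparable to $\e$. Therefore
\begin{equation}\label{sup}
\sup|s|+\|v\|\le C\e^{-1/2}[v]\qquad\text{if }v\perp\Kc .
\end{equation}

\subsection*{Proof of Proposition \ref{linear}}
Suppose that the estimate fails along a sequence $\e\to0$. We pass to subsequences freely, and assume that $(p,a)$ converges. Write $\kappa=\chi_0k+\sum\mu_iJ_i$. Pairing the equation with $J_i$ gives $|\mu_i|\le C\|f\|+O(\e^\infty)\|v\|$. If $[v]+|k|=0$ then $v=0$ and $f=-\kappa$, and the estimate holds. So we may normalize $[v]+|k|=1$. By \eqref{sup} we then have $\|f\|+\sum|\mu_i|=O(\e^2)$, and so
\begin{equation}\label{eq}
\Lc v=\chi_0k+O(\e^2).
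\end{equation}
We will reach a contradiction by showing that $[v]+|k|\to0$.

\emph{Step 1: the scale of the handles.} We claim that for every $R$
\begin{equation}\label{step1}
\e^{1/2}\sup\big(|Y'|+|s'|\big)\to0,\qquad \e^{-1/2}\sup_{d\le R\e}|v^\flat|\to0 .
\end{equation}
Take any points $t_\e\in\Gamma_i$ and set, near $t_\e$,
\[
v_\e=\e^{-1/2}\big(v-\ip{Y(t_\e)}\nu-s(t_\e)J\big).
\]
Then $\e^2\Lc v_\e=O(\e^{1/2})$, by \eqref{eq}, \eqref{small}, and \ref{test}(i) with $r=1$. Dilate by $1/\e$ at $t_\e$. By \eqref{decomp} and interior estimates, $v_\e$ and its gradient have uniform polynomial bounds. A subsequence converges in $C^1_{\mathrm{loc}}$ to a Jacobi field $\widehat v$ on a tower, and $\widehat v$ satisfies the hypothesis of \ref{liouville}(ii). So $\widehat v=\ip e\nu+\lambda D$. The rescaled functions $\e^{-1/2}(Y-Y(t_\e),s-s(t_\e))$ converge in $C^1_{\mathrm{loc}}$ to the least squares coefficients of $\widehat v$. By \eqref{odd} it follows that
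\begin{equation}\label{increment}
\e^{-1/2}\big(s(t_\e+2\pi\e)-s(t_\e)\big)\to2\pi\lambda .
\end{equation}

By \eqref{green} and \eqref{eq}, $F_v$ is constant on $\Gamma_i$ up to $O(\e^2)$. Also $F_J=0$, and the flux of $\ip{Y(t_\e)}\nu$ is $O(\e)$ by \ref{test}(ii). Averaging over a cell at $t_\e$ and using the rapid decay of $J$, we get
\[
\e^{-1/2}F_v\to\omega(\widehat v)=\lambda\,\omega(D).
\]
Fix a subsequence on which $\e^{-1/2}F_v$ tends to a constant $F_i$ on each $\Gamma_i$. Since $\omega(D)<0$ on every tower, the sign of $\lambda$ is opposite to that of $F_i$ for every choice of the points $t_\e$. If $F_i\ne0$, then \eqref{increment} shows that $s(t+2\pi\e)-s(t)$ has one strict sign on all of $\Gamma_i$ for small $\e$. This is impossible, since its integral is zero. Hence $\lambda=0$ for every choice of $t_\e$. Then $\widehat v$ is a translation field whose least squares coefficients vanish at the origin, so $\widehat v=0$. This proves \eqref{step1}.

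\emph{Step 2: larger scales.} We treat two cases together.
\begin{enumerate}[(a)]
\item We are given $t_\e\in\Gamma$ and $r=r_\e$ with $r\to0$ and $\e/r\to0$. We put $Y_0=Y(t_\e)$ and dilate by $1/r$ at $t_\e$.
\item We put $r=1$ and $Y_0=0$, and do not dilate.
\end{enumerate}
The surfaces converge, smoothly away from the double curve, to an immersed surface $W_\infty$. This is a pair of planes in case (a) and $W$ in case (b). Set
\[
\tilde v=r^{-1/2}\big(v-sJ-\ip{Y_0}\nu\big)=r^{-1/2}\big(\ip{Y-Y_0}\nu+v^\flat\big).
\]
By the Arzel\`a--Ascoli theorem $r^{-1/2}(Y-Y_0)$ converges locally uniformly to some $Y_\infty$. On compact sets away from the double curve, replacing $s$ by its value at a point within distance $O(r)$ changes $\tilde v$ by $O((\e/r)^N)$. After this replacement interior estimates apply, by \eqref{eq} and \eqref{small}. So $\tilde v$ converges locally uniformly there to a section $v_\infty$. We have $|v_\infty-\ip{Y_\infty}\nu|\le d^{1/2}$, so $v_\infty$ is continuous on each sheet. In case (a) it is bounded by a multiple of the square root of the distance to the origin.

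We show that $v_\infty$ satisfies the limit equation across the double curve. Let $Z$ be a fixed compactly supported vector field in the dilated coordinates in case (a), or a fixed vector field on $M$ in case (b). With $\psi=\ip Z\nu$,
\begin{equation}\label{weak}
\int_\Sigma\tilde v\,\Lc\psi=r^{-1/2}\int_\Sigma\psi\,\big(\Lc v-\Lc(sJ)-\Lc\ip{Y_0}\nu\big).
\end{equation}
Integration by parts, the coarea formula, and \ref{test}(ii) give
\[
\int_\Sigma\psi\,\Lc(sJ)=\int_\Sigma s\psi\,\Lc J-\int_\Gamma s'F_\psi\,dt=O\big(\e^{-1/2}\cdot(\e/r)\cdot r\big)=O(\e^{1/2}).
\]
In case (a) we also have $\int\psi\,\Lc\ip{Y_0}\nu=O(r)$, by \ref{test}(i) and \eqref{geom}. So the right side of \eqref{weak} tends to $0$ in case (a), and to $\int_W\chi_0k_\infty\ip Z\nu$ in case (b), where $k_\infty=\lim k$.

On the left side consider the region $\{d\le\delta r\}$ for a small fixed $\delta$. The term $O(r^{-2})$ in \ref{test}(i) contributes $O(\delta)$. On each cell $\Pi$ we have $\tilde v=\ip{e_\Pi}\nu+O\big(((\e+d)/r)^{1/2}\big)$ with a bounded constant vector $e_\Pi$. By \eqref{geom} the error, integrated against $\ip A{\nabla Z}$, contributes $O(\delta+(\e/r)^{1/2})$ in total. There are $O(r/\e)$ cells, so by \ref{test}(iii) the main terms contribute $O(\delta+\e/\delta r)$. An incomplete cell contributes $O(\e/r)$. Letting $\e\to0$ and then $\delta\to0$, we see that the left side of \eqref{weak} tends to $\int_{W_\infty}v_\infty\Lc\ip Z\nu$.

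Every test section of $W_\infty$ has the form $\ip Z\nu$. In case (a), therefore, $v_\infty$ is harmonic on each plane. It has sublinear growth and vanishes at the origin, so $v_\infty=0$. In case (b), $\Lc v_\infty=\chi_0k_\infty$ on $W$. Pairing with $k_\infty$ gives $k_\infty=0$. Then $v_\infty\in K$ and $v_\infty\perp\chi_0K$, so $v_\infty=0$. In both cases $Y_\infty=0$, since it is determined by its components normal to the two sheets. Consequently $r^{-1/2}v^\flat\to0$ locally uniformly away from the double curve.

\emph{Step 3: conclusion.} By \eqref{step1} and case (b), $|k|+\sup|Y|+\e^{1/2}\sup|s'|\to0$. So along a subsequence one of two quantities stays bounded below: the H\"older quotient of $Y$ at two points a distance $r$ apart, or $(\e+r)^{-1/2}|v^\flat|$ at a point a distance $r$ from $\Gamma$. If $r/\e$ is bounded this contradicts \eqref{step1}. If $\e/r\to0$ and $r\to0$ it contradicts case (a). If $r$ is bounded below it contradicts case (b). \qed

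\section{The main theorem}\label{Smain}

\begin{theorem}\label{main}
Let $\{W_p\}_{p\in\Pc}$ be a nondegenerate family in a closed Riemannian $3$-manifold $(M,g)$. Let $n^l$ be admissible vectors and let $\e_l\downarrow0$, with $\e_ln^l\to a\in(0,\infty)^I$. Suppose that the maximum of $p\mapsto\Ec_a(W_p)$ is not attained on $\partial\Pc$. Then for all large $l$ there is a closed embedded minimal surface $\Sigma_l\subset M$ with the following properties.
\begin{enumerate}[(i)]
\item Its Euler characteristic is $\chi(W)-2\sum_in_i^l$, and it is connected if the image of $W$ is connected.
\item $|\Sigma_l|=|W|-\max_p\Ec_{n^l}(W_p)+o(\e_l)$.
\item Every subsequence has a further subsequence which converges to $W_p$, for some maximum point $p$ of $\Ec_a$, as varifolds and smoothly away from $\Gamma$.
\end{enumerate}
The same holds with minima in place of maxima. In particular, if a configuration $W$ has no Jacobi fields and $\Lambda\ge1$, then $W$ has such a desingularization for every admissible $n$ with $\max n_i\le\Lambda\min n_i$ and $\min n_i$ sufficiently large.
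\end{theorem}

\begin{proof}
Take $\e=\e_l$, and use the parameter $\e_ln^l$ in the construction of Section \ref{Sinit}. Let $\mathcal H(v)=H+\Lc v+\mathcal Q(v)$ be the mean curvature of the normal graph of $v$ over $\Sigma$. The map $(v,\kappa)\mapsto\Lc v-\kappa$, from $(C^{2,1/2}\cap\Kc^\perp)\times\Kc$ to $C^{0,1/2}$, is Fredholm of index zero. By \ref{linear} and Schauder estimates at scale $\e$, it has an inverse of norm at most $\e^{-C}$. Since $\Sigma$ has bounded geometry at scale $\e$, after increasing $C$ we have
\[
\|\mathcal Q(v)-\mathcal Q(v')\|_{C^{0,1/2}}\le\e^{-C}\big(\|v\|_{C^{2,1/2}}+\|v'\|_{C^{2,1/2}}\big)\|v-v'\|_{C^{2,1/2}}
\]
on the ball of radius $\e^C$. By \eqref{small} and the contraction principle there is a unique small pair $(v,\kappa)$, with $v\perp\Kc$ and $\kappa\in\Kc$, such that $\mathcal H(v)=\chi_0k_\e+\kappa$. It is smaller than every power of $\e$, in every $C^m$ norm by elliptic estimates, so the graph is embedded.

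By the implicit function theorem $(v,\kappa)$ is smooth in $(p,\tau)$. The parameter derivatives of $\Sigma$ and of the generators of $\Kc$ are bounded by powers of $1/\e$. Differentiating the equation and the orthogonality conditions, we see that the parameter derivatives of $(v,\kappa)$ are also smaller than every power of $\e$. Let $\Sigma_{p,\tau}\subset(M,g)$ be the image of the graph under $\Psi_\e$. By \ref{balance}(i) and \eqref{spacing},
\[
|\Sigma_{p,\tau}|=|W|-\e\,\Ec_a(W_p)+o(\e)
\]
uniformly on the compact torus bundle of pairs $(p,\tau)$. For large $l$ this function attains its minimum at an interior point, with $p$ near the set of maximum points of $\Ec_a$.

At that point the mean curvature, which has the form $\chi_0k+\sum\mu_iJ_i$, is orthogonal to the normal velocities of $\Sigma_{p,\tau}$ in all parameter directions. The velocity in the direction $\tau_i$ is $-\e J_i+O(\e^\infty)$, and $\int J_i^2\ge\e/C$. As $J_i$ and $\chi_0$ have disjoint supports, this gives $\sum|\mu_i|\le C_N\e^N|k|$ for every $N$. Now vary $p$ in the direction which corresponds to $k$ in \ref{family}. The velocity is $k+O(\e)|k|$ on the support of $\chi_0$, and is at most $\e^{-C}|k|$ everywhere. Hence $\int\chi_0k^2=O(\e)|k|^2$. So $k=0$ and all $\mu_i=0$, and $\Sigma_l=\Sigma_{p,\tau}$ is minimal. Properties (i)--(iii) follow from the construction.

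For minima of $\Ec_a$ we maximize the area instead. The last assertion is the case where $\Pc$ is a point: any sequence of counterexamples has a subsequence along which $n/\min n_i$ converges.
\end{proof}

\begin{remark}
For pairs of great spheres in $\Sph^3$ the maximum of $\Ec_n$ occurs at $\theta=\pi/2$, where $c=2\log2$. Theorem \ref{main} gives surfaces of genus $n-1$ and area $8\pi-4\pi n^{-1}\log2+o(1/n)$. This agrees with the expansion of the area of $\xi_{n-1,1}$ found in \cite{HHT}.
\end{remark}

\section{Further results and discussion}\label{Sfur}

\subsection*{Triple points and higher multiplicity}
Here generic means that the metric belongs to a countable intersection of open dense sets in the $C^\infty$ topology. The next lemma is due to White \cite{W1,W2}.

\begin{lemma}\label{white}
For a generic metric on $M$, no connected closed embedded minimal surface has a nontrivial Jacobi field, and any two distinct such surfaces are transverse.
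\end{lemma}

\begin{proof}
The first assertion is the bumpy metrics theorem \cite{W1}. We recall an argument for the second. By the implicit function theorem and second countability, the surfaces without Jacobi fields form countably many branches, each defined over an open set of metrics. Transversality is an open condition. So it suffices to make two distinct such surfaces $T,T'$ transverse by an arbitrarily small change of metric.

By unique continuation $T\cap T'$ has measure zero in $T$. Under a conformal change supported away from $T'$, the surface $T'$ stays minimal, and $T$ moves with velocity $\Lc^{-1}f$, where $f$ can be any smooth section supported in $T\setminus T'$. These $f$ are dense in $L^2$, so the velocities are dense in $C^0$. Finitely many of them have no common zero, and the parametric transversality theorem applies to the corresponding family.
\end{proof}

\begin{theorem}\label{generic}
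For a generic metric on a closed $3$-manifold the following holds. Let $T_1,\dots,T_k$, $k\ge2$, be distinct connected closed embedded minimal surfaces with connected union, and let $m_1,\dots,m_k$ be positive integers. Then $m_1T_1+\dots+m_kT_k$ is a varifold limit of connected closed embedded minimal surfaces, each taken with multiplicity one.
\end{theorem}

\begin{proof}
Take a metric as in \ref{white}. List the surfaces, with repetitions according to their multiplicities, so that each one after the first meets an earlier one different from itself. We argue by induction along the list. Suppose that connected closed embedded minimal surfaces $\Sigma_l$ converge to the sum $V$ of an initial part of the list, and let $T$ be the next surface. For large $l$ we have $\Sigma_l\ne T$, since $V\ne T$.

We claim that $\Sigma_l$ meets $T$ for large $l$. Suppose not. Take a small ball around a point where $T$ crosses a surface occurring in $V$, and let $d_T$ be the signed distance to $T$ there. Along a subsequence the surfaces $\Sigma_l\cap\{d_T>0\}$ are stationary in the ball, and they converge to a stationary varifold. The limit is the sum of the part of $V$ in $\{d_T>0\}$ and a varifold carried by $T$ and tangent to $T$. Test it with $\phi\nabla d_T$, where $\phi\ge0$ is a bump function positive at the center. The second summand has zero first variation because $T$ is minimal. The first has negative first variation, by the divergence theorem and transversality. This contradiction proves the claim.

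By \ref{white}, $\Sigma_l$ and $T$ together form a configuration without Jacobi fields. It has no triple points because both surfaces are embedded, and its image is connected. By \ref{main}, $\Sigma_l+T$ is a limit of connected closed embedded minimal surfaces. A diagonal sequence converges to $V+T$.
\end{proof}

At a triple point of the $T_j$ the construction first resolves one double curve. It then resolves the intersection of the resulting tower with the third sheet at a much smaller scale. Note also that letting $m_1\to\infty$ gives connected embedded minimal surfaces of unbounded area whose normalized varifolds converge to that of $T_1$. No stability of $T_1$ is needed, in contrast with \cite{SZ}.

\subsection*{Clifford tori and equidistribution}

\begin{theorem}\label{equi}
There are connected closed embedded minimal surfaces $\Sigma_N$ in the round $\Sph^3$ such that for every continuous function $f$
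\[
\lim_{N\to\infty}\frac1{|\Sigma_N|}\int_{\Sigma_N}f=\frac1{2\pi^2}\int_{\Sph^3}f .
\]
\end{theorem}

\begin{proof}
For $p\in\Sph^2$ let $\T_p$ be the Clifford torus which is the preimage of the great circle $p^\perp$ under the Hopf map. We work in $M=\Sph^3/\Z_3$, where $\Z_3$ acts along the Hopf fibers. On the torus $\{(e^{i\xi},e^{i\eta})/\sqrt2\}$ the Jacobi fields are spanned by the sines and cosines of $\xi\pm\eta$. Only those of $\xi-\eta$ descend to $M$, and these come from moving $p$.

Call $(p_1,\dots,p_N)$ \emph{general} if every three of the $p_i$ are linearly independent. Then the tori $\T_{p_i}/\Z_3$ form a configuration in which the $i$th and $j$th meet along two fibers, at a constant angle $\theta_{ij}$ with $\cos\theta_{ij}=p_i\cdot p_j$. Any compact connected smooth domain of general $N$-tuples is a nondegenerate family. If both entries of $a$ belonging to the pair $ij$ equal $1/w_{ij}$, then $\Ec_a$ is a constant multiple of
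\[
F_w=\sum_{i<j}w_{ij}\,c(\theta_{ij}),\qquad\text{where}\qquad c(\theta)=2\log2-\sum_{k\ge1}\frac{\cos^{2k}\theta}{k(2k-1)} .
\]
This function is continuous on $(\Sph^2)^N$. We study its maximum points for weights with $|w_{ij}-1|<1/N$.

\emph{Maximum points equidistribute.} Let $\mu=N^{-1}\sum\delta_{p_i}$, and let $\sigma$ be the uniform probability measure on $\Sph^2$. Since $\int(p\cdot q)^{2k}d\sigma(q)$ is independent of $p$,
\[
\frac2{N^2}F_w=\iint c\,d\sigma\,d\sigma-\sum_{k\ge1}\frac1{k(2k-1)}\Big|\int p^{\otimes2k}\,d(\mu-\sigma)\Big|^2+O(1/N).
\]
The average of the left side over $(\Sph^2)^N$ is $\iint c\,d\sigma\,d\sigma+O(1/N)$. So at a maximum point the sum over $k$ is $O(1/N)$. Hence $\mu\to\sigma$ on even continuous functions, for any choice of the weights and of the maximum points.

\emph{The lines $\R p_i$ are distinct at a maximum point.} Otherwise move one of the coinciding points by $\pm h$ along a geodesic, and average the two values of $F_w$. The smooth terms change by $O(h^2)$, while each term with a coincidence gains $w_{ij}c(h)\sim w_{ij}h^2\log(1/h)$. This contradicts maximality.

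\emph{For large $N$ and almost every $w$, all maximum points are general.} As a function of $\cos\theta$, $c$ has nonzero derivative except at $0$. So the image of the linear map $w\mapsto dF_w$ is spanned by the $d(p_i\cdot p_j)$ with $p_i\cdot p_j\ne0$. By rotation invariance its rank is at most $2N-3$.

We show that equality holds at maximum points. Cover $\Sph^2$ by finitely many open caps of radius $\pi/5$. For large $N$ each cap, and each nonempty intersection of two caps, contains three independent vectors among the $\pm p_i$. Two vectors in one cap are not orthogonal. So a variation annihilated by the above differentials preserves all inner products within a cap to first order, and is an infinitesimal rotation there. These rotations agree on overlapping caps, so the variation is a single infinitesimal rotation.

Let $\mathcal O$ be the open set where the lines are distinct and the rank is $2N-3$. The pairs $(p,w)$ with $p\in\mathcal O$ and $dF_w(p)=0$ form a vector bundle over $\mathcal O$. Its quotient by the free action of $SO(3)$ is a manifold of the same dimension as the space of weights. The pairs with $p$ not general form a null set in this manifold, so their weights form a null set. This proves the assertion.

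Fix a large $N$ and such a weight $w$. Let $\Pc$ be a component, containing a maximum point, of the superlevel set of $F_w$ at a regular value just below the maximum. It consists of general $N$-tuples, and \ref{main} applies. Lifting to $\Sph^3$ we obtain closed embedded minimal surfaces which converge to $\sum_i\T_{p_i}$ for some maximum point. They are connected by \cite{Fr}. The mean of $f$ over $\T_p$ is an even continuous function of $p$, and by $SU(2)$-invariance its $\sigma$-integral is the mean of $f$ over $\Sph^3$. So the normalized area measures of $\sum_i\T_{p_i}$ converge to the normalized volume measure, and a diagonal sequence completes the proof.
\end{proof}

\subsection*{Remaining questions}
Triple points are treated here only for unions of embedded surfaces and for generic metrics. We do not treat a triple point whose three branches belong to a single double curve, since \eqref{spacing} then forces the three towers to have comparable scales. Tangential intersections, unbounded ratios $n_i/n_j$, and curves along which three or more sheets meet, as in the symmetric examples of \cite{KW}, also lie outside Theorem \ref{main}.

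\begin{thebibliography}{99}
\bibitem{AB} A. Ambrosetti and M. Badiale, \emph{Variational perturbative methods and bifurcation of bound states from the essential spectrum}, Proc. Roy. Soc. Edinburgh Sect. A 128 (1998).
\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).
\bibitem{CS} J. Choe and M. Soret, \emph{New minimal surfaces in $\Sph^3$ desingularizing the Clifford tori}, Math. Ann. 364 (2016).
\bibitem{ChS} A. C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, arXiv:2509.18630.
\bibitem{Fr} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).
\bibitem{HHT} L. Heller, S. Heller, and M. Traizet, \emph{Area estimates for high genus Lawson surfaces via DPW}, J. Differential Geom. 124 (2023).
\bibitem{K1} N. Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. 47 (1997).
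\bibitem{K2} N. Kapouleas, \emph{Constructions of minimal surfaces by gluing minimal immersions}, in Global theory of minimal surfaces, Clay Math. Proc. 2 (2005).
\bibitem{K3} N. Kapouleas, \emph{Doubling and desingularization constructions for minimal surfaces}, in Surveys in geometric analysis and relativity, Adv. Lect. Math. 20 (2011); arXiv:1012.5788.
\bibitem{KW} N. Kapouleas and D. Wiygul, \emph{Minimal surfaces in the three-sphere by desingularizing intersecting Clifford tori}, Math. Ann. 383 (2022); arXiv:1701.05658.
\bibitem{Ket} D. Ketover, \emph{Equivariant min-max theory}, arXiv:1612.08692.
\bibitem{KP} P. Kuchment and Y. Pinchover, \emph{Liouville theorems and spectral edge behavior on abelian coverings of compact manifolds}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{La} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).
\bibitem{MMP} F. Mahmoudi, R. Mazzeo, and F. Pacard, \emph{Constant mean curvature hypersurfaces condensing on a submanifold}, Geom. Funct. Anal. 16 (2006).
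\bibitem{MNS} F. C. Marques, A. Neves, and A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. 216 (2019).
\bibitem{MR} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481 (1991).
\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem{SZ} A. Song and X. Zhou, \emph{Generic scarring for minimal hypersurfaces along stable hypersurfaces}, Geom. Funct. Anal. 31 (2021).
\bibitem{Tr} M. Traizet, \emph{Construction de surfaces minimales en recollant des surfaces de Scherk}, Ann. Inst. Fourier 46 (1996).
\bibitem{W1} B. White, \emph{On the bumpy metrics theorem for minimal submanifolds}, Amer. J. Math. 139 (2017).
\bibitem{W2} B. White, \emph{Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents}, arXiv:1901.05148.
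\end{thebibliography}

\end{document}
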